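\documentclass[a4paper,fleqn,leqno]{article}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ie}{\mathcal{I}_{\rm e}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Su}{\mathsf{S}}
\newcommand{\Rc}{\mathsf{R}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
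\newtheorem{remark}[theorem]{Remark}

\title{Equilibria of the contact process on general graphs:\\ the weak survival regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the contact process on an arbitrary infinite connected graph of bounded degree and, more generally, on a countable set with symmetric infection rates and site-dependent recovery rates. The infection \emph{survives} if it never disappears, and is \emph{recurrent} if it returns to a given site at arbitrarily late times.

Salzano and Schonmann showed that there are at most two extremal equilibria when survival and recurrence have the same probability. In this paper we prove the converse, on every graph and for all but countably many infection rates: if the two probabilities differ, then there is a \emph{continuum} of extremal equilibria. Thus, for these rates, the number of extremal equilibria is $1$, $2$ or $2^{\aleph_0}$. No rate below the recurrence threshold is exceptional. In particular, on every graph and for every rate strictly between the thresholds for survival and recurrence, the empty state is joined to the upper equilibrium by a continuous increasing arc of mixing equilibria. Non-uniqueness in this \emph{weak survival regime} was discovered by Durrett and Schinazi for homogeneous trees.

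On a general graph there is neither a boundary nor a decay estimate to work with. Instead, we compare the dual process with two \emph{non-interacting} copies of itself, and show that these eventually separate. The main observation is that, after a time reversal, the number of encounters between such copies is controlled by a derivative with respect to the infection rate.

\medskip\noindent
\emph{Keywords:} Contact process, invariant measures, weak survival, duality, pivotal points, inhomogeneity.

\medskip\noindent
\emph{MSC 2020:} Primary 60K35; Secondary 82C22.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

\subsection{Background and targets}

The \emph{contact process}, introduced in \cite{H74}, is the basic stochastic model for an infection that confers no immunity. Individuals sit at the vertices of a graph. Infected individuals recover at rate $1$, and pass the infection to each neighbour at rate $\lambda$. As for any interacting particle system, a first task is to find out which equilibria there are. Two are always present, although they may coincide: the point mass $\delta_\emptyset$ at the healthy state, and the \emph{upper equilibrium} $\bar\nu$, which is reached when initially everybody is infected.

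On $\mathbb{Z}^d$ there are no other extremal equilibria (see \cite{BG90}, \cite{L99}). In \cite{P92} it was found that trees can have two distinct thresholds $\lambda_{\rm s}<\lambda_{\rm r}$, between which the infection survives with positive probability but leaves every finite set for good. This is the \emph{weak survival regime}. On a homogeneous tree there are infinitely many extremal equilibria in this regime \cite{DS95}, \cite{L96}, and only two above it \cite{Z96}. The additional equilibria are built from the special geometry of the tree, for instance by asking whether the infection survives inside a given branch.

Weak survival is not confined to homogeneous trees. It occurs on many inhomogeneous trees \cite{PS01}, and on all sufficiently non-amenable graphs \cite{S01}. The ergodic theory of the contact process on general graphs of bounded degree was developed in \cite{SS97}, \cite{SS99}. There it was shown that if the recurrence probability $r$ equals the survival probability $s$, then all equilibria are mixtures of $\delta_\emptyset$ and $\bar\nu$. This leaves the case $r<s$, and with it two questions. Does weak survival by itself force the existence of further extremal equilibria? Can their total number be finite and larger than two? To the best of our knowledge both questions have remained open, even for transitive graphs. The accounts in \cite{L99}, \cite{Ly00}, \cite{StSw14} describe non-uniqueness in the weak survival regime for trees.

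In the present paper we answer the first question with yes and the second with no, on every graph and for all $\lambda$ outside a countable set. This set does not meet $(0,\lambda_{\rm r})$, so that we obtain a continuum of extremal equilibria for \emph{every} $\lambda\in(\lambda_{\rm s},\lambda_{\rm r})$. On quasi-transitive graphs the only value that may remain undecided is $\lambda=\lambda_{\rm r}$. The resulting trichotomy is a counterpart of the fact that percolation on a transitive graph has $0$, $1$ or $\infty$ infinite clusters \cite{NS81}, except that it needs no homogeneity.

The following problems are not resolved here:
\begin{itemize}
\item[(A)] Decide whether the trichotomy also holds at the exceptional rates.
\item[(B)] Describe \emph{all} extremal equilibria, together with their domains of attraction.
\end{itemize}

Several ingredients of the proof are classical. Establishing extremality by comparing interacting duals with independent ones goes back to the ergodic theory of the voter model and the symmetric exclusion process (see \cite{HL75} and \cite[Chapters V and VIII]{L85}). In \cite{PZ21}, separation of pairs of trajectories is the hypothesis under which a family of equilibria is built for critical contact models of branching type. Spontaneous infection is the `ghost field' of percolation theory, used for the contact process in \cite{AJ07}. We also use one half of Russo's formula \cite{R81}, and the idea that differentiability restricts encounters between clusters is familiar from \cite{AKN87}. The new step is to use time reversal to turn Russo's formula into a bound on the encounters of two \emph{independent} contact processes that both run \emph{forward} in time.

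\subsection{Outline}

Section~\ref{s.main} defines the model and states the main theorems. Section~\ref{s.dual} introduces the auxiliary processes, proves that independent copies separate, and deduces an asymptotic factorisation property. Section~\ref{s.proofs} constructs the equilibria and proves the main theorems. Section~\ref{s.disc} discusses the scope of the method. Appendix~\ref{app} contains proofs of the standard facts that we use.

\section{Main theorems}
\label{s.main}

In Section~\ref{ss.def} we set up the model. In Section~\ref{ss.results} we recall what is known when survival and recurrence agree, and state our results for the complementary case.

\subsection{Definition of the system}
\label{ss.def}

Let $V$ be a countably infinite set of \emph{sites}, with a distinguished site $o$. Fix functions $a\colon V\times V\to[0,\infty)$ and $\kappa\colon V\to(0,\infty)$, and a parameter $\lambda\in(0,\infty)$. The state of the system is the set $\eta\subseteq V$ of infected sites, which evolves as follows:
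\begin{itemize}
\item[(1)] An infected site $x$ \emph{recovers} at rate $\kappa(x)$.
\item[(2)] An infected site $x$ \emph{infects} a healthy site $y$ at rate $\lambda a(x,y)$.
\end{itemize}
The following assumption is in force throughout the paper.

\begin{assumption}{\bf [Symmetric infection]}
\label{ass}
\begin{itemize}
\item $a(x,y)=a(y,x)$, $a(x,x)=0$ and $\sum_{z\in V} a(x,z)<\infty$ for all $x,y\in V$.
\item The graph on $V$ whose edges are the pairs $\{x,y\}$ with $a(x,y)+a(y,x)>0$ is connected.
\item In the absence of recoveries, an infection started from a single site a.s.\ reaches only finitely many sites in finite time.
\end{itemize}
\end{assumption}

\noindent
The last condition does not depend on $\lambda$. By comparison with a Yule process, it holds when $\sup_x\sum_z a(x,z)<\infty$. The main example is the usual contact process on an infinite connected graph of bounded degree, for which $a$ is the adjacency matrix and $\kappa\equiv1$.

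We use the \emph{graphical representation} $\omega$. It consists of independent Poisson processes on $\R$: \emph{recovery marks} at $x$ with rate $\kappa(x)$, and \emph{arrows} from $x$ to $y$ with rate $\lambda a(x,y)$. For $t\le u$, a \emph{path} from $(x,t)$ to $(y,u)$ is a right-continuous function $\gamma\colon[t,u]\to V$ with $\gamma(t)=x$ and $\gamma(u)=y$ that makes finitely many jumps, all along arrows, and meets no recovery mark during $(t,u]$. If there is such a path, then we write $(x,t)\to(y,u)$. The process started from $\eta$ is
\begin{equation}
X^\eta_t:=\{y\in V\colon\,(x,0)\to(y,t)\text{ for some }x\in\eta\},\qquad t\ge0.
\end{equation}
It is \emph{additive}, i.e., $X_t^{\eta\cup\zeta}=X_t^\eta\cup X_t^\zeta$. Its semigroup is denoted by $(P_t)_{t\ge0}$. We identify the state space with $\{0,1\}^V$, endowed with the product topology. An \emph{equilibrium} is an invariant probability measure. We write $\I$ for the convex set of equilibria, endowed with the weak topology, and $\Ie$ for its set of extreme points.

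Let $\V$ be the collection of finite subsets of $V$. When started from $A\in\V$, the process is a non-explosive Markov chain on $\V$. We denote it by $X=(X_t)_{t\ge0}$ and its law by $\P^A$, and abbreviate $\P^o:=\P^{\{o\}}$. The events of \emph{survival} and \emph{recurrence} are
\begin{equation}
\Su:=\{X_t\ne\emptyset\text{ for all }t\},\qquad
\Rc:=\{o\in X_t\text{ for arbitrarily large }t\}.
\end{equation}
Put
\begin{equation}
s_\lambda(A):=\P^A(\Su),\qquad r_\lambda(A):=\P^A(\Rc),\qquad
r_{\lambda+}(A):=\lim_{\lambda'\downarrow\lambda}r_{\lambda'}(A).
\end{equation}
For $A=\{o\}$ we write $s(\lambda)$, $r(\lambda)$, $r(\lambda+)$. All these quantities are non-decreasing in $\lambda$. The two thresholds are
\begin{equation}
\lambda_{\rm s}:=\inf\{\lambda\colon\,s(\lambda)>0\}\ \le\
\lambda_{\rm r}:=\inf\{\lambda\colon\,r(\lambda)>0\}.
\end{equation}
Finally, $\bar\nu$ is the law of $\{x\colon X^{\{x\}}\text{ survives}\}$, and $\nu_{\rm r}$ is the law of $\{x\colon X^{\{x\}}\text{ is recurrent}\}$. Both are equilibria. The second was introduced in \cite{SS97}, and equals $\delta_\emptyset$ when $r(\lambda)=0$.

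\subsection{Finitely many versus infinitely many equilibria}
\label{ss.results}

We start from the following known criterion. Since our setting is slightly more general than that of \cite{SS97}, the short proof is included in Appendix~\ref{app}.

\begin{theorem}{\bf [One or two equilibria]} {\rm \cite{SS97}}
\label{T.known}
If $s(\lambda)=0$, then $\I=\{\delta_\emptyset\}$. If $r(\lambda)=s(\lambda)>0$, then $\Ie=\{\delta_\emptyset,\bar\nu\}$ with $\bar\nu\ne\delta_\emptyset$.
\end{theorem}

Our first result goes in the opposite direction.

\begin{theorem}{\bf [Continuum of equilibria]}
\label{T.cont}
If $r(\lambda+)<s(\lambda)$, then $\Ie$ has the cardinality of the continuum.
\end{theorem}

\begin{definition}{\bf [Regular rates]}
The rate $\lambda$ is called \emph{regular} if $r(\lambda+)=r(\lambda)$. \hfill$\Box$
\end{definition}

\noindent
Every $\lambda<\lambda_{\rm r}$ is regular. Since $r$ is monotone, at most countably many rates are not regular. Theorems~\ref{T.known}--\ref{T.cont} therefore give the following.

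\begin{corollary}{\bf [Trichotomy]}
\label{C.tri}
For every regular $\lambda$, and hence for all but countably many $\lambda$,
\begin{equation}
|\Ie|=
\begin{cases}
1, &\text{if } s(\lambda)=0,\\
2, &\text{if } r(\lambda)=s(\lambda)>0,\\
2^{\aleph_0}, &\text{if } r(\lambda)<s(\lambda).
\end{cases}
\end{equation}
\end{corollary}

At regular rates we can say more. Call $\mu\in\I$ \emph{mixing} if $\lim_{t\to\infty}\mu(u\,P_tv)=\mu(u)\mu(v)$ for all $u,v\in L^2(\mu)$.

\begin{theorem}{\bf [Arc of mixing equilibria]}
\label{T.arc}
Suppose that $\lambda$ is regular and $r(\lambda)<s(\lambda)$. Then there is a family of equilibria $\mu_\rho$, $\rho\in[r(\lambda),s(\lambda)]$, such that:
\begin{itemize}
\item[{\rm (a)}] $\mu_\rho(o\in\eta)=\rho$.
\item[{\rm (b)}] $\rho\mapsto\mu_\rho$ is continuous and stochastically increasing, with $\mu_{r(\lambda)}=\nu_{\rm r}$ and $\mu_{s(\lambda)}=\bar\nu$.
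\item[{\rm (c)}] Every $\mu_\rho$ is mixing and extremal.
\end{itemize}
\end{theorem}

\noindent
The range of densities is the largest possible. Indeed, an extremal equilibrium other than $\delta_\emptyset$ has no atom at $\emptyset$, so by Lemma~\ref{L.std}(d) below its density at $o$ lies in $[r(\lambda),s(\lambda)]$.

Behind both theorems lies the following fact. We say that two set-valued processes $X,Y$ \emph{separate} if $X_t\cap Y_t=\emptyset$ for all sufficiently large $t$.

\begin{theorem}{\bf [Separation of independent copies]}
\label{T.sep}
Let $X,Y$ be independent contact processes started from $A,C\in\V$. Then, for every $\lambda$,
\begin{equation}
\P(X\text{ and }Y\text{ do not separate})\le r_{\lambda+}(A)\,r_{\lambda+}(C).
\end{equation}
If $\lambda$ is regular, then a.s.\ $X$ and $Y$ separate unless both are recurrent.
\end{theorem}

Call the system \emph{quasi-transitive} if the group of bijections of $V$ that preserve $a$ and $\kappa$ has finitely many orbits.

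\begin{corollary}{\bf [Phase diagram]}
\label{C.phase}
\begin{itemize}
\item[{\rm (a)}] For every $\lambda\in(\lambda_{\rm s},\lambda_{\rm r})$, a continuous increasing arc of distinct mixing extremal equilibria joins $\delta_\emptyset$ to $\bar\nu$.
\item[{\rm (b)}] If the system is quasi-transitive, then $|\Ie|$ equals $1$ for $\lambda<\lambda_{\rm s}$, equals $2^{\aleph_0}$ for $\lambda_{\rm s}<\lambda<\lambda_{\rm r}$, and equals $2$ for $\lambda>\lambda_{\rm r}$.
\end{itemize}
\end{corollary}

\begin{remark}
The only case not decided by Theorems~\ref{T.known}--\ref{T.cont} is $r(\lambda)<s(\lambda)\le r(\lambda+)$. For quasi-transitive systems this can only happen at $\lambda=\lambda_{\rm r}$. It does happen there on homogeneous trees, where $\Ie$ is known to be infinite by other methods (see \cite{Ly00}). \hfill$\Box$
\end{remark}

\begin{remark}
The symmetry of $a$ cannot be dropped. The one-sided contact process on $\mathbb{Z}$ is never recurrent, and survives for large $\lambda$. Yet it has at most two extremal equilibria, by \cite[Theorem III.3.13]{L85}. \hfill$\Box$
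\end{remark}

\section{Dual processes: comparison with independent copies}
\label{s.dual}

In Section~\ref{ss.aux} we recall self-duality and define two auxiliary processes. In Section~\ref{ss.fb} we compare the two and obtain separation. In Section~\ref{ss.ind} we compare the dual started from a union of two sets with two non-interacting duals. In Section~\ref{ss.concl} we combine these comparisons.

\subsection{Basic dual and auxiliary processes}
\label{ss.aux}

For $A\in\V$ and a probability measure $\mu$ on $\{0,1\}^V$, put
\begin{equation}
e_A(\eta):=\one_{\{\eta\cap A=\emptyset\}},\qquad f_\mu(A):=\mu(e_A).
\end{equation}
The functions $e_A$ span the space of local functions. Hence $f_\mu$ determines $\mu$, and weak convergence of measures amounts to pointwise convergence of the functions $f_\mu$. Since $a$ is symmetric, the law of $\omega$ is preserved when time and all arrows are reversed. This gives the \emph{self-duality} relation
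\begin{equation}
\label{e.dual}
(P_te_A)(\eta)=\P^A(X_t\cap\eta=\emptyset).
\end{equation}

Call a bounded function $h\colon\V\to\R$ \emph{harmonic} if $h(A)=\E^A[h(X_t)]$ for all $A$ and $t$. The probability of an event that is invariant under time shifts is a harmonic function of the initial state, so $s_\lambda$ and $r_\lambda$ are harmonic. By \eqref{e.dual},
\begin{equation}
\mu\in\I\quad\Longleftrightarrow\quad f_\mu\text{ is harmonic}.
\end{equation}
In particular, $\I$ is compact. By additivity, $f_{\bar\nu}=1-s_\lambda$ and $f_{\nu_{\rm r}}=1-r_\lambda$.

Let $\F_t:=\sigma(X_u\colon u\le t)$ and $\F_\infty:=\sigma(X)$. For $\mu\in\I$, the process $(f_\mu(X_t))_{t\ge0}$ is a bounded right-continuous martingale, so that
\begin{equation}
U_\mu:=\lim_{t\to\infty}f_\mu(X_t)
\end{equation}
exists a.s.\ and $\E^A[U_\mu\mid\F_t]=f_\mu(X_t)$. Similarly, $r_\lambda(X_t)=\P^A(\Rc\mid\F_t)\to\one_\Rc$ a.s. We write
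\begin{equation}
\ell(x):=\int_0^\infty\one_{\{x\in X_t\}}\,\d t
\end{equation}
for the total time during which $x$ is infected. The following facts are proved in Appendix~\ref{app}.

\begin{lemma}{\bf [Standard facts]}
\label{L.std}
\begin{itemize}
\item[{\rm (a)}] $\P^C(X_1=A)>0$ for all $A,C\in\V$ with $C\ne\emptyset$. With $p(A):=\P^o(X_1=A)$, every harmonic $h\ge0$ satisfies $h(A)\le h(\{o\})/p(A)$.
\item[{\rm (b)}] A.s.\ on $\Su$, $\ell(x)>0$ for infinitely many $x$.
\item[{\rm (c)}] A.s.\ on $\Rc$, $\ell(x)=\infty$ for all $x$. A.s.\ on $\Rc^c$, every site is infected only during a bounded set of times.
\item[{\rm (d)}] Every $\mu\in\I$ satisfies $f_\mu\ge1-s_\lambda$. If, moreover, $\mu(\{\emptyset\})=0$, then $f_\mu\le1-r_\lambda$.
\end{itemize}
\end{lemma}

Let $\omega'$ be an independent copy of $\omega$. The process $X$ is always built from $\omega$, and we continue to write $\P^A$ for the joint law.

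\begin{definition}{\bf [Forward and backward cluster of $o$]}
For $t\in\R$, put
\begin{equation}
\begin{aligned}
Z_t&:=\{x\in V\colon\,(o,u)\to(x,t)\text{ in }\omega'\text{ for some }u\le t\},\\
B_t&:=\{x\in V\colon\,(x,t)\to(o,u)\text{ in }\omega\text{ for some }u\ge t\}.
\end{aligned}
\end{equation}
\hfill$\Box$
\end{definition}

\noindent
Thus, $Z$ is a stationary contact process in which $o$ is kept infected, and it is independent of $X$. For $x\ne o$, the function $t\mapsto\one_{\{x\in Z_t\}}$ is right-continuous. It jumps down only at recovery marks of $\omega'$ at $x$, and jumps up only at arrows of $\omega'$ into $x$. In particular, it has finitely many jumps in bounded intervals.

The process $B$ is far from independent of $X$. Nevertheless, for fixed $t$ the set $B_t$ depends only on the part of $\omega$ after time $t$, and by time reversal it has the same law as $Z_t$. Hence
\begin{equation}
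\label{e.swap}
\big((X_u)_{0\le u\le t},\,Z_t\big)\ \overset{\rm law}{=}\ \big((X_u)_{0\le u\le t},\,B_t\big)
\qquad\text{for every fixed }t\ge0.
\end{equation}
Let $\tau:=\inf\{t\ge0\colon o\in X_t\}$. Since $\{\tau<\infty\}=\{X_0\cap B_0\ne\emptyset\}$, we have
\begin{equation}
\label{e.phi}
\varphi_\lambda(A):=\P^A(\tau<\infty)=\P(A\cap Z_0\ne\emptyset).
\end{equation}

\subsection{Comparison between forward and backward clusters}
\label{ss.fb}

Let $\Lambda$ be the set of $\lambda\in(0,\infty)$ at which all the functions $\lambda\mapsto\varphi_\lambda(A)$, $A\in\V$, have a finite derivative. These are countably many non-decreasing functions. By Lebesgue's theorem, $\Lambda$ has full measure, and so it is dense in $(0,\infty)$.

For $A\in\V$, define
\begin{equation}
N_\lambda(A):=\int_0^\infty\sum_{x\in V}\kappa(x)\,\P^A\big(\tau>t,\ X_t\cap Z_t=\{x\}\big)\,\d t.
\end{equation}

\begin{proposition}{\bf [Pivotal bound]}
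\label{P.piv}
For $\lambda\in\Lambda$ and $A\in\V$,
\begin{equation}
N_\lambda(A)\le\lambda\,\frac{\partial}{\partial\lambda}\varphi_\lambda(A)<\infty.
\end{equation}
\end{proposition}

\begin{proof}
Consider the following set and its weighted length, both of which are functions of $\omega$:
\begin{equation}
\begin{aligned}
{\rm Piv}&:=\{(x,t)\colon\,0<t<\tau,\ X_t\cap B_t=\{x\}\},\\
\Pi&:=\sum_{x\in V}\kappa(x)\int_0^\infty\one_{\{(x,t)\in{\rm Piv}\}}\,\d t.
\end{aligned}
\end{equation}
By \eqref{e.swap} and Tonelli's theorem, $\E^A[\Pi]=N_\lambda(A)$.

If ${\rm Piv}\ne\emptyset$, then there is a path from $A\times\{0\}$ to $\{o\}\times[0,\infty)$. Any such path $\gamma$ ends at a time $\ge\tau$, and so satisfies $\gamma(t)\in X_t\cap B_t$ for all $t<\tau$. It therefore passes through every point of ${\rm Piv}$.

Now fix $\eps>0$, and add to $\omega$ independent recovery marks with rate $\eps\kappa(x)$ at each $x$. Given $\omega$, one of the new marks falls in ${\rm Piv}$ with probability $1-\e^{-\eps\Pi}$. In that case $o$ is reached in the original system but not in the new one. The new system has recovery rates $(1+\eps)\kappa$, and so is a time change of the system with parameter $\lambda/(1+\eps)$. Hence
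\begin{equation}
\varphi_\lambda(A)-\varphi_{\lambda/(1+\eps)}(A)\ge\E^A\big[1-\e^{-\eps\Pi}\big].
\end{equation}
Divide by $\eps$, let $\eps\downarrow0$ and apply Fatou's lemma.
\end{proof}

In terms of $B$, the number $N_\lambda(A)$ measures pivotal points. In terms of $Z$, it counts how often $X$ and $Z$ lose contact.

\begin{proposition}{\bf [Separation at almost every rate]}
\label{P.ae}
Let $\lambda\in\Lambda$ and $A\in\V$. Then $X$ and $Z$ separate $\P^A$-a.s.\ on $\Rc^c$.
\end{proposition}

\begin{proof}
Put $J_t:=\one_{\{X_t\cap Z_t\ne\emptyset\}}$. In a bounded time interval $X$ involves only finitely many sites, and so $J$ is right-continuous with finitely many jumps in bounded intervals.

A site can leave $X\cap Z$ only at a recovery mark, and a.s.\ no two marks of $\omega$ and $\omega'$ occur at the same time. Consequently, if $J$ jumps down at time $t$, then $X_{t-}\cap Z_{t-}=\{x\}$ for some $x$, and $(x,t)$ is a recovery mark of $\omega$ or $\omega'$. The indicator of $\{t\le\tau,\ X_{t-}\cap Z_{t-}=\{x\}\}$ is predictable for the filtration generated by $(\omega,\omega')$, and the marks at $x$ have total rate $2\kappa(x)$. The compensation formula for Poisson processes and Proposition~\ref{P.piv} give
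\begin{equation}
\E^A\big[\#\{t\in(0,\tau)\colon\,J_{t-}=1,\ J_t=0\}\big]\le2N_\lambda(A)<\infty.
\end{equation}
Therefore, a.s.\ on $\{\tau=\infty\}$, the process $J$ is eventually constant. Call its final value $J_\infty$. Using the independence of $X$ and $Z$, the stationarity of $Z$, \eqref{e.phi} and the Markov property, we get
\begin{equation}
\begin{aligned}
\P^A(\tau=\infty,\,J_\infty=1)
&\le\limsup_{t\to\infty}\P^A(\tau>t,\,J_t=1)\\
&=\limsup_{t\to\infty}\E^A\big[\one_{\{\tau>t\}}\,\varphi_\lambda(X_t)\big]
=\lim_{t\to\infty}\P^A(t<\tau<\infty)=0.
\end{aligned}
\end{equation}
Thus, for every initial set, $X$ and $Z$ separate a.s.\ on $\{\tau=\infty\}$.

Finally, $\Rc^c=\bigcup_{n\in\N}\{o\notin X_t\text{ for all }t\ge n\}$. Given $X_n=C$, the pair $(X_{n+t},Z_{n+t})_{t\ge0}$ has the law of $(X_t,Z_t)_{t\ge0}$ under $\P^C$. Applying the above to this pair, for all $n$ and $C$, we obtain the claim.
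\end{proof}

To pass to arbitrary rates, we single out the trajectories of $X$ that are certain to separate from $Z$.

\begin{definition}{\bf [Separating trajectories]}
Put
\begin{equation}
q(X):=\P^A(X\text{ and }Z\text{ do not separate}\mid X),\qquad \Q:=\{q(X)=0\}\in\F_\infty,
\end{equation}
where the conditional probability is computed by integrating over $Z$ with the trajectory $X$ held fixed. \hfill$\Box$
\end{definition}

\noindent
The function $q$ does not depend on $A$. Since $Z$ is stationary, $\Q$ is invariant under time shifts of $X$. Since $o\in Z_t$ for all $t$, we have $\Q\cap\Rc=\emptyset$.

\begin{proposition}{\bf [Separation at arbitrary rates]}
\label{P.all}
For every $\lambda$ and $A\in\V$,
\begin{equation}
\label{e.Qc}
\P^A(\Q^c)\le r_{\lambda+}(A).
\end{equation}
If $\lambda$ is regular, then $\P^A(\Q\cup\Rc)=1$ for all $A\in\V$.
\end{proposition}

\begin{proof}
Pick $\lambda'\in\Lambda$ with $\lambda'>\lambda$. By adding independent arrows to $\omega$ and to $\omega'$, we obtain processes $X'$ and $Z'$ with parameter $\lambda'$ such that $X_t\subseteq X'_t$ and $Z_t\subseteq Z'_t$ for all $t$, and such that $(X,X')$ is independent of $(Z,Z')$. By Proposition~\ref{P.ae}, a.s.\ on the event that $X'$ is not recurrent, $X'$ and $Z'$ separate, and hence so do $X$ and $Z$. Integrating over $Z$, we find that
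\begin{equation}
\E^A\big[q(X)\,\one_{\{X'\text{ is not recurrent}\}}\big]=0.
\end{equation}
Hence $\P^A(\Q^c)\le r_{\lambda'}(A)$. Letting $\lambda'\downarrow\lambda$ along $\Lambda$, we get \eqref{e.Qc}.

The function $h(A):=\P^A(\Q^c\setminus\Rc)$ is non-negative and harmonic. Since $\Rc\subseteq\Q^c$, \eqref{e.Qc} gives $h(\{o\})\le r(\lambda+)-r(\lambda)$. If $\lambda$ is regular, then Lemma~\ref{L.std}(a) yields $h\equiv0$.
\end{proof}

\subsection{Comparison with non-interacting duals}
\label{ss.ind}

For $A,C\in\V$, let $g(A,C)$ be the probability that two independent contact processes started from $A$ and $C$ intersect at some time $t\ge0$.

\begin{lemma}{\bf [Late copies are avoided]}
\label{L.meet}
Let $A,C\in\V$, and let $X$ start from $C$.
\begin{itemize}
\item[{\rm (a)}] If $Y$ is an independent contact process started from $A$, then $X$ and $Y$ separate a.s.\ on $\Q$.
\item[{\rm (b)}] $\lim_{t\to\infty}\E^C[g(A,X_t)\,\one_\Q]=0$.
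\end{itemize}
\end{lemma}

\begin{proof}
Build $Y$ from the part of $\omega'$ after time $0$. The event $G:=\{A\subseteq Z_0\}$ is independent of $(X,Y)$, and has probability at least $p(A)>0$. On $G$ we have $Y_t\subseteq Z_t$ for all $t\ge0$. Therefore
\begin{equation}
p(A)\,\P^C(\Q,\ X\text{ and }Y\text{ do not separate})\le\E^C[q(X)\,\one_\Q]=0,
\end{equation}
which is (a).

Let $H_t:=\{X_u\cap Z_u\ne\emptyset\text{ for some }u\ge t\}$. The same inclusion shows that $p(A)\,g(A,D)\le\P^D(H_0)$ for all $D\in\V$. By the Markov property of $X$, and because $Z$ is stationary and independent of $X$, we have $\P^{X_t}(H_0)=\P^C(H_t\mid\F_t)$. Hence
\begin{equation}
p(A)\,\E^C[g(A,X_t)\,\one_\Q]\le\E^C\big[\P^C(H_t\mid\F_t)\,\one_\Q\big]
=\E^C\big[\one_{H_t}\,\P^C(\Q\mid\F_t)\big].
\end{equation}
As $t\to\infty$, $\P^C(\Q\mid\F_t)\to\one_\Q$ in $L^1$, while $H_t$ decreases to the event that $X$ and $Z$ do not separate. So the right-hand side tends to $\E^C[q(X)\,\one_\Q]=0$, which is (b).
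\end{proof}

A \emph{source} is a function $b\colon V\to[0,\infty)$ with finite non-empty support. Given a source, put
\begin{equation}
W_b:=\int_0^\infty\sum_{x\in X_t}b(x)\,\d t\in[0,\infty].
\end{equation}
Independently of $\omega$, place Poisson points on each half-line $\{y\}\times[0,\infty)$ with rate $b(y)$. Let $\pi_b$ be the law of the set of sites $x$ such that there is a path from $(x,0)$ to at least one of these points. By additivity,
\begin{equation}
f_b(A):=f_{\pi_b}(A)=\E^A\big[\e^{-W_b}\big].
\end{equation}
Clearly, $\pi_b$ is stochastically increasing in $b$. After time reversal, $\pi_b$ is the minimal equilibrium of the system in which each site $y$ is also infected spontaneously at rate $b(y)$.

\begin{lemma}{\bf [Approximate factorisation]}
\label{L.fact}
For every source $b$ and all $A,C\in\V$,
\begin{equation}
|f_b(A\cup C)-f_b(A)f_b(C)|\le g(A,C).
\end{equation}
\end{lemma}

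\begin{proof}
We may assume that $A\cap C=\emptyset$, since otherwise $g(A,C)=1$. Let $X,Y$ be independent contact processes started from $A,C$, and let $\sigma$ be the first time at which they intersect. Before $\sigma$, the union $X\cup Y$ loses each of its sites $x$ at rate $\kappa(x)$, and gains each outside site $y$ at rate $\lambda\sum_{x\in X\cup Y}a(x,y)$. At time $\sigma$ one process infects a site occupied by the other, which does not change the union. Thus, if we follow $X\cup Y$ up to time $\sigma$ and afterwards continue with a fresh graphical representation, then we obtain a contact process $\tilde X$ started from $A\cup C$.

On $\{\sigma=\infty\}$ we have $W_b(\tilde X)=W_b(X)+W_b(Y)$. So the $[0,1]$-valued random variables $\e^{-W_b(\tilde X)}$ and $\e^{-W_b(X)}\e^{-W_b(Y)}$ agree outside an event of probability $g(A,C)$. Taking expectations, we get the claim.
\end{proof}

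\subsection{Conclusion}
\label{ss.concl}

The bound in Lemma~\ref{L.fact} does not depend on the source, and so it is inherited by limits. This leads to the following class.

\begin{definition}{\bf [Factorising equilibria]}
\label{D.M}
Let $\M$ be the set of $\mu\in\I$ such that
\begin{itemize}
\item[(i)] $|f_\mu(A\cup C)-f_\mu(A)f_\mu(C)|\le g(A,C)$ for all $A,C\in\V$,
\item[(ii)] $f_\mu(A)\le1-r_\lambda(A)$ for all $A\in\V$. \hfill$\Box$
\end{itemize}
\end{definition}

\noindent
The set $\M$ is closed. Since $r_\lambda(X_t)\to\one_\Rc$ a.s., property (ii) implies that
\begin{equation}
\label{e.U0}
U_\mu=0\quad\text{a.s.\ on }\Rc,\qquad\mu\in\M.
\end{equation}
We will tell equilibria apart by means of the number
\begin{equation}
w(\mu):=\E^o\big[(1-U_\mu)\,\one_\Q\big],\qquad\mu\in\I.
\end{equation}

\begin{theorem}{\bf [Rigidity of factorising equilibria]}
\label{T.rigid}
Let $\mu\in\M$.
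\begin{itemize}
\item[{\rm (a)}] If $\nu\in\I$ is absolutely continuous with respect to $\mu$, then $w(\nu)=w(\mu)$.
\item[{\rm (b)}] If $\lambda$ is regular, then $\mu$ is mixing and extremal, and $\mu(o\in\eta)=r(\lambda)+w(\mu)$.
\end{itemize}
\end{theorem}

\begin{proof}
By property (i), $|f_\mu(A\cup X_t)-f_\mu(A)f_\mu(X_t)|\le g(A,X_t)$. Hence Lemma~\ref{L.meet}(b) gives
\begin{equation}
\label{e.asfact}
\lim_{t\to\infty}\E^C\big[f_\mu(A\cup X_t)\,\one_\Q\big]=f_\mu(A)\,\E^C\big[U_\mu\one_\Q\big],
\qquad A,C\in\V.
\end{equation}

(a) Put $v_t(\eta):=\P^o(\{X_t\cap\eta=\emptyset\}\cap\Q)$. By Fubini's theorem, $\mu(e_Av_t)=\E^o[f_\mu(A\cup X_t)\one_\Q]$. So \eqref{e.asfact} says that
\begin{equation}
\label{e.weak}
\lim_{t\to\infty}\mu(u\,v_t)=\mu(u)\,\E^o[U_\mu\one_\Q]
\end{equation}
for $u=e_A$, and hence for all local $u$. Since $0\le v_t\le1$ and local functions are dense in $L^1(\mu)$, \eqref{e.weak} holds for all $u\in L^1(\mu)$. Taking $u=\d\nu/\d\mu$, we get $\nu(v_t)\to\E^o[U_\mu\one_\Q]$. On the other hand, because $\nu\in\I$,
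\begin{equation}
\nu(v_t)=\E^o\big[f_\nu(X_t)\,\one_\Q\big]\to\E^o[U_\nu\one_\Q].
\end{equation}
The two limits coincide, and so $w(\nu)=w(\mu)$.

(b) By Proposition~\ref{P.all}, the disjoint events $\Q$ and $\Rc$ together have probability $1$. On $\Rc$ we have $f_\mu(A\cup X_t)\le f_\mu(X_t)\to0$ a.s., by \eqref{e.U0}. For the same reason, $\E^C[U_\mu\one_\Q]=\E^C[U_\mu]=f_\mu(C)$. So \eqref{e.dual} and \eqref{e.asfact} give
\begin{equation}
\mu(e_A\,P_te_C)=\E^C\big[f_\mu(A\cup X_t)\big]\to f_\mu(A)f_\mu(C)=\mu(e_A)\,\mu(e_C).
\end{equation}
Since local functions are dense in $L^2(\mu)$ and $P_t$ is a contraction on $L^2(\mu)$, it follows that $\mu$ is mixing.

Suppose that $\mu=\alpha\nu+(1-\alpha)\nu'$ with $\nu,\nu'\in\I$ and $\alpha\in(0,1)$. Then $u:=\d\nu/\d\mu$ is bounded, and $\nu(e_C)=\mu(u\,P_te_C)\to\mu(e_C)$ for all $C\in\V$. So $\nu=\mu$, and $\mu$ is extremal. Finally, by \eqref{e.U0},
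\begin{equation}
\mu(o\in\eta)=\E^o[1-U_\mu]=\P^o(\Rc)+\E^o[(1-U_\mu)\one_\Q]=r(\lambda)+w(\mu).
\end{equation}
\end{proof}

\section{Proofs: trichotomy and weak survival regime}
\label{s.proofs}

In Section~\ref{ss.sources} we construct elements of $\M$ with a prescribed value of $w$. In Section~\ref{ss.final} we combine this construction with the results of Section~\ref{s.dual}. Theorem~\ref{T.sep} can be proved right away.

\begin{proof}[Proof of Theorem~\ref{T.sep}]
Apply Lemma~\ref{L.meet}(a) to $X$ and to $Y$. We find that a.s.\ the two processes separate unless both trajectories lie in $\Q^c$. Since $X$ and $Y$ are independent, both claims follow from Proposition~\ref{P.all}.
\end{proof}

\subsection{Equilibria generated by distant sources}
\label{ss.sources}

\begin{lemma}{\bf [Receding sources]}
\label{L.limit}
Let $(b_n)_{n\in\N}$ be sources such that every site lies in the support of only finitely many of them. Suppose that $\pi_{b_n}$ converges weakly to $\mu$. Then $\mu\in\M$, and
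\begin{equation}
\label{e.limit}
\lim_{n\to\infty}\E^A\big[\e^{-W_{b_n}}\one_E\big]=\E^A[U_\mu\one_E],\qquad A\in\V,\ E\in\F_\infty.
\end{equation}
\end{lemma}

\begin{proof}
Fix $t\ge0$ and $E\in\F_t$. By the Markov property,
\begin{equation}
\E^A\big[\e^{-W_{b_n}}\one_E\big]
=\E^A\Big[\exp\Big(-\int_0^t\sum_{x\in X_u}b_n(x)\,\d u\Big)\,f_{b_n}(X_t)\,\one_E\Big].
\end{equation}
Only finitely many sites are infected up to time $t$, so a.s.\ the integral vanishes for large $n$. By bounded convergence, the right-hand side tends to $\E^A[f_\mu(X_t)\one_E]$.

Taking for $E$ the whole space, we see that $f_\mu$ is harmonic, i.e., $\mu\in\I$. Consequently, $\E^A[f_\mu(X_t)\one_E]=\E^A[U_\mu\one_E]$, which proves \eqref{e.limit} for $E\in\bigcup_t\F_t$. Every event in $\F_\infty$ can be approximated in probability by such events, and all the integrands lie in $[0,1]$. So \eqref{e.limit} holds in general.

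Property (i) in Definition~\ref{D.M} follows from Lemma~\ref{L.fact}. By Lemma~\ref{L.std}(c), $W_{b_n}=\infty$ a.s.\ on $\Rc$. Hence $f_{b_n}\le1-r_\lambda$, which gives property (ii).
\end{proof}

\begin{proposition}{\bf [Tuning the sources]}
\label{P.tune}
Suppose that $m:=\P^o(\Su\cap\Q)>0$, and let $\Theta\subset(0,m)$ be countable. Then there are $\mu^\theta\in\M$, $\theta\in\Theta$, stochastically increasing in $\theta$, such that $w(\mu^\theta)=\theta$. In particular, $w(\M)\supseteq(0,m)$.
\end{proposition}

\begin{proof}
Let $(V_n)_{n\in\N}$ be finite sets that increase to $V$. By Lemma~\ref{L.std}(b), there are finite non-empty sets $\Gamma_n\subseteq V\setminus V_n$ such that $L_n:=\sum_{x\in\Gamma_n}\ell(x)$ satisfies
\begin{equation}
\P^o(\Su\cap\{L_n=0\})\le\tfrac1n.
\end{equation}
Since $\Q\subseteq\Rc^c$, Lemma~\ref{L.std}(c) shows that $L_n<\infty$ a.s.\ on $\Q$. For $n>1/m$, the function
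\begin{equation}
\psi_n(c):=\E^o\big[(1-\e^{-cL_n})\,\one_\Q\big],\qquad c\in(0,\infty),
\end{equation}
is therefore continuous and strictly increasing, with
\begin{equation}
\lim_{c\downarrow0}\psi_n(c)=0,\qquad
\lim_{c\to\infty}\psi_n(c)=\P^o(\Q\cap\{L_n>0\})\ge m-\tfrac1n.
\end{equation}
Hence, for every $\theta\in\Theta$ and all large $n$, there is a unique $c_n(\theta)\in(0,\infty)$ with $\psi_n(c_n(\theta))=\theta$, and $c_n(\theta)$ is increasing in $\theta$.

Put $b_n^\theta:=c_n(\theta)\one_{\Gamma_n}$, so that $W_{b_n^\theta}=c_n(\theta)L_n$. By compactness and a diagonal argument, there is a subsequence along which $\pi_{b_n^\theta}$ converges to a limit $\mu^\theta$ for every $\theta\in\Theta$. Stochastic order is preserved under weak limits, so $\mu^\theta$ is increasing in $\theta$. Lemma~\ref{L.limit}, with $E=\Q$, gives $\mu^\theta\in\M$ and $w(\mu^\theta)=\theta$. The last claim follows by taking $\Theta$ to be a singleton.
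\end{proof}

\subsection{Completion of the proofs}
\label{ss.final}

We need two classical facts. First, if $K$ is a metrisable compact convex subset of a locally convex space, then its extreme points form a $G_\delta$-set, and every point of $K$ is the barycentre of a probability measure on this set (Choquet's theorem, see \cite[Sections 1 and 3]{Ph01}). Second, an uncountable $G_\delta$-subset of a compact metric space has the cardinality of the continuum (see \cite[Sections 3 and 6]{K95}).

\begin{proof}[Proof of Theorem~\ref{T.cont}]
By \eqref{e.Qc},
\begin{equation}
m=\P^o(\Su\cap\Q)\ge s(\lambda)-r(\lambda+)>0.
\end{equation}
Suppose that $\Ie$ is countable. By Choquet's theorem, every $\mu\in\M$ is then a countable convex combination of elements of $\Ie$. In particular, some $\nu\in\Ie$ is absolutely continuous with respect to $\mu$, and Theorem~\ref{T.rigid}(a) gives $w(\mu)=w(\nu)$. So $w(\M)$ is contained in the countable set $w(\Ie)$, which contradicts Proposition~\ref{P.tune}. Hence $\Ie$ is an uncountable $G_\delta$-subset of $\I$, and the claim follows.
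\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.arc}]
Abbreviate $r=r(\lambda)$ and $s=s(\lambda)$. Since $\lambda$ is regular, $\Q=\Rc^c$ a.s., and so $m=s-r$. Apply Proposition~\ref{P.tune} with $\Theta$ countable and dense in $(0,m)$, and put $\mu_{r+\theta}:=\mu^\theta$. By Theorem~\ref{T.rigid}(b), $\mu_\rho(o\in\eta)=\rho$ for all $\rho\in r+\Theta$.

For $\rho<\rho'$ in $r+\Theta$, the function $f_{\mu_\rho}-f_{\mu_{\rho'}}$ is non-negative and harmonic, and equals $\rho'-\rho$ at $\{o\}$. So Lemma~\ref{L.std}(a) gives
\begin{equation}
0\le f_{\mu_\rho}(A)-f_{\mu_{\rho'}}(A)\le\frac{\rho'-\rho}{p(A)},\qquad A\in\V.
\end{equation}
Since $\M$ is compact, $\rho\mapsto\mu_\rho$ therefore extends to a continuous map from $[r,s]$ to $\M$. The extension is stochastically increasing and satisfies (a). Part (c) follows from Theorem~\ref{T.rigid}(b).

It remains to identify the endpoints. The harmonic functions $1-r_\lambda-f_{\mu_r}$ and $f_{\mu_s}-(1-s_\lambda)$ are non-negative, by Definition~\ref{D.M}(ii) and Lemma~\ref{L.std}(d), respectively. By (a), both vanish at $\{o\}$. By Lemma~\ref{L.std}(a) they vanish identically, i.e., $\mu_r=\nu_{\rm r}$ and $\mu_s=\bar\nu$.
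\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.phase}]
For $\lambda_{\rm s}<\lambda<\lambda_{\rm r}$ we have $r(\lambda)=r(\lambda+)=0<s(\lambda)$ and $\nu_{\rm r}=\delta_\emptyset$. So (a) follows from Theorem~\ref{T.arc}. The first two cases of (b) follow from Corollary~\ref{C.tri}.

Let $\lambda>\lambda_{\rm r}$. We use the argument of \cite{SS97} for transitive graphs. By Lemma~\ref{L.std}(c), up to null sets $\Rc$ does not depend on the choice of $o$, and so $x\mapsto r_\lambda(\{x\})$ is constant on orbits. By Lemma~\ref{L.std}(a) this function is positive, and hence it is bounded below by some $c>0$. On $\Su$ we therefore have $r_\lambda(X_t)\ge c$ for all $t$. Since $r_\lambda(X_t)\to\one_\Rc$ a.s., it follows that $r(\lambda)=s(\lambda)>0$, and Theorem~\ref{T.known} applies.
\end{proof}

\section{Discussion}
\label{s.disc}

For the voter model, a one-parameter family of equilibria exists when two dual random walks can avoid each other, and the parameter is the conserved density. The contact process has no conserved quantity, and its dual is a growing cloud of interacting particles. Still, the mechanism behind non-uniqueness is similar. Lack of recurrence makes occupation times finite, so that the effect of a distant source can be tuned continuously. Separation prevents the resulting limit from being a mere mixture of $\nu_{\rm r}$ and $\bar\nu$.

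A direct approach to separation would be to estimate the probability that two independent copies started from $o$ intersect at time $t$. By self-duality this equals $\P^o(o\in X_{2t})$. However, lack of recurrence is a qualitative property, and provides no rate of decay for this probability. A graph may contain finite regions that are rarely reached but hold the infection for a very long time. Proposition~\ref{P.ae} avoids the difficulty by counting the \emph{number} of encounters and ignoring their duration. An encounter can only end when the overlap is a single site, and under \eqref{e.swap} single-site overlaps become pivotal points.

The price is that we need room to increase $\lambda$ slightly without creating additional recurrence, and this is where the exceptional rates come from. The proof of Theorem~\ref{T.cont} uses only that $\P^o(\Su\cap\Q)>0$. Problem (A) is therefore reduced to the situation where almost every surviving trajectory has a positive chance of meeting $Z$ at arbitrarily late times. As to Problem (B), Theorem~\ref{T.rigid} shows that $\M\subseteq\Ie$ at regular rates. We do not know whether $\Ie=\M\cup\{\delta_\emptyset\}$.

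\appendix

\section{Standard facts about recurrence}
\label{app}

The arguments in this appendix are well known for graphs of bounded degree (see \cite{SS97}). We give them in our setting to keep the paper self-contained.

\begin{proof}[Proof of Lemma~\ref{L.std}]
(a) By connectedness, the chain can go from $C\ne\emptyset$ to $A$ in finitely many jumps of positive rate: first infect a finite superset of $A$, then let the superfluous sites recover. All total jump rates are finite, so $\P^C(X_1=A)>0$. If $h\ge0$ is harmonic, then $h(\{o\})=\E^o[h(X_1)]\ge p(A)h(A)$.

(b) Fix $C\in\V$. From any subset of $C$ the process dies out within unit time with a probability that is bounded away from zero. So a surviving process a.s.\ does not stay inside $C$ forever. Since $\V$ is countable, a.s.\ on $\Su$ infinitely many sites get infected, each for a positive amount of time.

(c) Fix $x\in V$, $C\in\V$ and $n\in\N$. Let $E_n$ be the event that there is a $t\ge n$ with $C\subseteq X_u$ for all $u\in[t,t+1]$. By the Markov property and monotonicity, for rational $t\ge n$,
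\begin{equation}
\P^A(E_n\mid\F_t)\ge c\,\one_{\{x\in X_t\}},\qquad
c:=\P^{\{x\}}\big(C\subseteq X_u\text{ for all }u\in[1,2]\big)>0.
\end{equation}
By L\'evy's zero-one law, the left-hand side tends to $\one_{E_n}$ a.s. If $x$ is infected at arbitrarily large times, then by right-continuity it is infected at arbitrarily large rational times, and so $E_n$ occurs a.s. Thus, a.s.\ on the event that \emph{some} site is infected at arbitrarily large times,
\begin{equation}
\label{e.cover}
\text{every }C\in\V\text{ is fully infected during arbitrarily late unit time intervals.}
\end{equation}
This implies both claims.

(d) On $\Su^c$ we have $U_\mu=f_\mu(\emptyset)=1$, and so $f_\mu(A)=\E^A[U_\mu]\ge1-s_\lambda(A)$. The function $f_\mu$ is decreasing with respect to inclusion. So \eqref{e.cover} shows that, a.s.\ on $\Rc$,
\begin{equation}
U_\mu\le\inf_{C\in\V}f_\mu(C)=\mu(\{\emptyset\}).
\end{equation}
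If $\mu(\{\emptyset\})=0$, then $f_\mu(A)=\E^A[U_\mu]\le1-r_\lambda(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.known}]
If $s(\lambda)=0$, then $s_\lambda\equiv0$ by Lemma~\ref{L.std}(a). Lemma~\ref{L.std}(d) then gives $f_\mu\equiv1$ for all $\mu\in\I$, i.e., $\I=\{\delta_\emptyset\}$.

If $r(\lambda)=s(\lambda)>0$, then $r_\lambda\equiv s_\lambda$, by Lemma~\ref{L.std}(a) applied to $s_\lambda-r_\lambda$. By Lemma~\ref{L.std}(d), any equilibrium without an atom at $\emptyset$ equals $\bar\nu$. Every $\mu\in\I\setminus\{\delta_\emptyset\}$ is a convex combination of $\delta_\emptyset$ and the equilibrium $\mu(\,\cdot\mid\eta\ne\emptyset)$, which has no such atom. So $\I$ is the segment with endpoints $\delta_\emptyset$ and $\bar\nu$. These are distinct because $\bar\nu(o\in\eta)=s(\lambda)>0$.
\end{proof}

\end{document}
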